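\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\Fl}{\overline{\BF}_\ell}
\newcommand{\Zl}{\overline{\BZ}_\ell}
\newcommand{\Ql}{\overline{\BQ}_\ell}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Gbar}{\overline{\Gamma}}
\newcommand{\Hbar}{\overline{H}{}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Level, type and number of mod $\ell$ representations\\ of arithmetic fundamental groups\\
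{\small (The refined form of Serre's conjecture for function fields)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a global function field of characteristic $p$ and $\ell\ne p$ an odd prime. We prove that every irreducible representation $G_K\to\GL_n(\Fl)$ comes from a cusp form whose level is its Artin conductor. Nothing is assumed about $n$, the image or the ramification. The inertial types of the cusp form can be prescribed freely away from one place. They can be prescribed at all places, subject to abelian reciprocity, unless the representation is induced from an extension generated by $\ell$-power roots of unity, in which case this can fail. The underlying lifting theorem applies to every split reductive group. We also count unramified mod $\ell$ representations over $\BF_{q^m}$. Their number agrees asymptotically with the $\ell$-adic count of Drinfeld and Yu, apart from a set of primes $\ell$ whose product is $e^{O(m)}$.
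\end{abstract}

\section{Statement of main results: the refined Serre conjecture for function fields}

Let $\widetilde X$ be a smooth, projective, geometrically connected curve over the field $k$ with $q$ elements and characteristic $p$, and let $K$ be its function field. For a place $v$ of $K$ we write $G_v\supset I_v$ for a decomposition group and its inertia subgroup. Throughout, $\ell$ is an odd prime different from $p$, all representations are continuous, and an embedding $\overline\BQ\hookrightarrow\Ql$ is fixed.

Lafforgue \cite{Laf} attaches to each cuspidal automorphic representation $\pi$ of $\GL_n(\mathbf A_K)$ with central character of finite order an irreducible $\ell$-adic representation $\rho_\pi$ of $G_K$, with the same conductor. Every irreducible, finitely ramified representation with determinant of finite order is obtained in this way. An irreducible representation $\rhobar:G_K\to\GL_n(\Fl)$ \emph{arises from} $\pi$ if it is the reduction of $\rho_\pi$.

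B\"ockle and Khare \cite{BK1} proposed, as an analog of Serre's conjecture, that every such $\rhobar$ arises from some $\pi$. This follows from de Jong's conjecture \cite{dJ}, which Gaitsgory proved for odd $\ell$ in \cite{Ga}. No new ramified places are needed, by work of de Jong, Drinfeld \cite{Dr2} and Luo \cite{Lu}. These results do not control $\pi$ at the places where $\rhobar$ ramifies. The refined form of the conjecture asks for the smallest conceivable level, which is the Artin conductor $N(\rhobar)$. It was obtained in \cite{BK2} for representations with large image and restricted ramification. We prove it without such hypotheses.

\begin{theorem}\label{level}
Every irreducible representation $\rhobar:G_K\to\GL_n(\Fl)$ arises from a cuspidal automorphic representation of conductor $N(\rhobar)$.
\end{theorem}

This is a consequence of a local-global principle for inertial types. Let $s(\rhobar)$ be the number of irreducible constituents of $\rhobar|_{G_{K\bar k}}$, and let $\mathrm{Art}_v$ be the local reciprocity map.

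\begin{theorem}\label{types}
Let $\rhobar:G_K\to\GL_n(\Fl)$ be irreducible and put $s=s(\rhobar)$. For each place $v$ let $\rho_v:G_v\to\GL_n(\Zl)$ be a lift of $\rhobar|_{G_v}$, unramified for almost all~$v$.
\begin{itemize}
\item[(a)] For any place $w$, the representation $\rhobar$ arises from a cuspidal $\pi$ with $\rho_\pi|_{I_v}\cong\rho_v|_{I_v}$ over $\Ql$ for all $v\neq w$.
\item[(b)] Suppose that $\ell$ does not divide $(q^s-1)/(q-1)$. Then $\rhobar$ arises from a cuspidal $\pi$ with $\rho_\pi|_{I_v}\cong\rho_v|_{I_v}$ for all $v$ if and only if
\begin{equation}\label{recip}
\prod_v\det\rho_v(\mathrm{Art}_v(a))=1\qquad\text{for all }a\in k^*.
\end{equation}
\end{itemize}
\end{theorem}

The hypothesis of (b) says that $\rhobar$ is not induced from a proper extension of $K$ generated by $\ell$-power roots of unity. It holds whenever $\rhobar$ is geometrically irreducible, even if $\ell$ divides both $n$ and $q-1$. It cannot be dropped (Remark~\ref{sharp}). The exception is the counterpart of the classical one, for representations induced from $\BQ(\sqrt{-3})$ or $\BQ(i)$, in Carayol's lemma \cite{Ca}.

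Theorem~\ref{types} is an analog for $\GL_n$ of the theorems of Diamond and Taylor \cite{DT} and Gee \cite{Ge}. We deduce it from Theorem~\ref{general}, which treats every split reductive group and every odd $\ell\ne p$. For general groups the closest earlier results are those of \cite{BHKT}, where $\ell$ is restricted in terms of the group and types are not prescribed, and of \cite{FKP}, where $\ell$ is large and auxiliary ramification is allowed.

\medskip

Once every $\rhobar$ is known to occur at its own level, one can try to count the $\rhobar$. Suppose $\widetilde X$ has genus $g\ge2$. Let $T_n(m)$ be the number of irreducible $n$-dimensional $\Ql$-representations of $\pi_1(\widetilde X_{\bar k})$ that are fixed by the $m$-th power of Frobenius. Let $T_{n,\ell}(m)$ be the corresponding number for $\Fl$. By Drinfeld \cite{Dr1} for $n=2$ and Yu \cite{Yu} in general,
\begin{equation}\label{yu}
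T_n(m)\sim q^{md}\quad(m\to\infty),\qquad d=n^2(g-1)+1 .
\end{equation}
B\"ockle and Khare \cite{BK3} conjecture that Drinfeld's count also gives the size of $T_{2,\ell}(m)$ for $m$ prime to $\ell$. We show that very few primes can deviate from it, in any rank.

\begin{theorem}\label{count}
Let $n\geq2$. One has $T_{n,\ell}(m)\le T_n(m)$, and there is a constant $C=C(\widetilde X,n)$ such that for all $m\ge1$
$$\sum_{\ell\,\nmid\,2p}\max\bigl\{0,\;T_n(m)-T_{n,\ell}(m)-Cq^{m(d-1)}\bigr\}\,\log\ell\;\le\;C\,m\,q^{md}.$$
In particular, for $\varepsilon>0$ and $m$ large, the product of all primes $\ell\nmid 2p$ with $T_{n,\ell}(m)<(1-\varepsilon)q^{md}$ is at most $e^{2Cm/\varepsilon}$.
\end{theorem}

The results fall short in two respects. The exceptional primes in Theorem~\ref{count} may vary with $m$, so the conjecture of \cite{BK3}, in which $\ell$ is fixed, is not proved here. Also $\ell=2$ is not treated, because we rely on \cite{Ga}.

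\section{Proof of the lifting theorems}

We first state the general lifting theorem and deduce Theorems \ref{level} and \ref{types} from it. Its proof occupies the subsections that follow.

Let $\CO$ be the ring of integers of a finite extension $E$ of $\BQ_\ell$, with uniformizer $\varpi$ and residue field $\BF$. Let $G$ be a split connected reductive group over $\CO$, and let $\nu:G\to G^{\rm ab}=G/G^{\rm der}$ be its maximal torus quotient. We denote by $\Fg$ and $\Fc$ the Lie algebras of $G$ and $G^{\rm ab}$ over $\BF$, and put $c=\dim\Fc$. By $\dim G$ we mean $\dim\Fg$. A homomorphism to the points of $G$ over a field is \emph{irreducible} if its image lies in no proper parabolic subgroup over the algebraic closure. The \emph{type} of a representation $G_v\to G(\Ql)$ is the $G(\Ql)$-conjugacy class of its restriction to $I_v$.

Let $S$ be a non-empty finite set of places. Put $X=\widetilde X\setminus S$, $\Gamma=\pi_1(X)$ and $\Gbar=\pi_1(X_{\bar k})$. We fix $\phi\in\Gamma$ lifting the Frobenius element of $G_k=\Gamma/\Gbar$. A representation $\rhobar:\Gamma\to G(\BF)$ makes $\Fg$ a $\Gamma$-module, whose $\Gbar$-coinvariants we write as $\Fg_{\Gbar}$.

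\begin{theorem}\label{general}
Let $\rhobar:\Gamma\to G(\BF)$ be irreducible, let $\Sigma\subset S$, and for each $v\in\Sigma$ let $\rho_v:G_v\to G(\CO)$ be a lift of $\rhobar|_{G_v}$. If $\Sigma=S$, assume that
\begin{itemize}
\item[(i)] $\nu\circ\rhobar$ has a lift $\eta:\Gamma\to G^{\rm ab}(\CO)$ that agrees with $\nu\circ\rho_v$ on $I_v$ for all $v\in S$, and
\item[(ii)] the map $\bigl(\Fg_{\Gbar}(-1)\bigr)^{G_k}\to\Fc(-1)$ induced by $\nu$ is injective.
\end{itemize}
Then $\rhobar$ has a lift $\rho:\Gamma\to G(\Zl)$ such that $\nu\circ\rho$ has finite order and $\rho|_{G_v}$ has the same type as $\rho_v$ for all $v\in\Sigma$.
\end{theorem}

For $\GL_n$ we shall use Clifford theory in the following form, which holds because $G_k$ is procyclic (cf.\ \cite[Lemma 2.2]{Lu}). Let $K_s$ be the constant extension of $K$ of degree $s=s(\rhobar)$. Then
\begin{equation}\label{clifford}
\rhobar\cong\Ind_{G_{K_s}}^{G_K}\overline\sigma
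\end{equation}
with $\overline\sigma$ geometrically irreducible. The $s$ geometric constituents of $\rhobar$ are pairwise non-isomorphic, and Frobenius permutes them cyclically.

\begin{proof}[Proof of Theorem~\ref{types}]
Let $S$ be non-empty and contain all places at which $\rho_v$ ramifies, and take $\CO$ large enough. For (a), we include $w$ in $S$ and apply Theorem~\ref{general} with $\Sigma=S\setminus\{w\}$, followed by Lafforgue's theorem.

In (b), condition (\ref{recip}) is necessary by the reciprocity law for $\det\rho_\pi$. Suppose it holds. The $\det\rho_v$ then define a character of finite order of the open subgroup $(\prod_v\CO_{K_v}^*)/k^*$ of the id\`ele class group. We extend it to an id\`ele class character $\eta$ of finite order. The reduction of $\eta$ differs from $\det\rhobar$ by an unramified character. After correcting $\eta$ by a Teichm\"uller lift we obtain (i).

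For (ii), the traces on the $s$ geometric constituents identify $\Fg_{\Gbar}$ with $\BF^s$, and $\nu=\det$ induces the sum map. Geometric Frobenius acts on $\BF^s(-1)$ as $q$ times a cyclic shift. So there are no invariants unless $q^s=1$ in $\BF$. In that case they are spanned by $(1,q,\dots,q^{s-1})$, for a suitable ordering, and the sum of these coordinates is non-zero by hypothesis. Hence Theorem~\ref{general} applies with $\Sigma=S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{level}]
Suppose first that $s=1$. At each place take the lift $\rho_v$ provided by Proposition~\ref{minimal} below. It has the same conductor as $\rhobar|_{G_v}$. On $I_v$ its determinant is the Teichm\"uller lift of $\det\rhobar$, so (\ref{recip}) holds. The conductor depends only on the type, and Theorem~\ref{types}(b) gives the result.

In general, apply this case over $K_s$ to the representation $\overline\sigma$ of (\ref{clifford}), and let $\sigma$ be the resulting lift. Then $\Ind\,\sigma$ lifts $\rhobar$, so it is irreducible, and its determinant has finite order. Since $K_s/K$ is unramified, the conductor of an induced representation is the norm of the conductor, both over $\Ql$ and over $\Fl$. Thus $\Ind\,\sigma$ has conductor $N(\rhobar)$.
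\end{proof}

\begin{remark}\label{sharp}
Let $K=k(t)$ with $q\equiv-1\pmod{4\ell}$. Let $\theta$ and $\xi$ be characters of $G_{K_2}$ that cut out $t^{1/4}$ and $t^{1/\ell}$. Frobenius inverts both on $G_{K\bar k}$, so the reduction $\rhobar$ of $\Ind\,\theta$ is irreducible, with $s=2$. Take for $\rho_v$ the restriction of $\Ind(\theta\xi)$ at $t=0$, and that of $\Ind\,\theta$ elsewhere. All the determinants are unramified, so (\ref{recip}) holds. A lift with these types would be a tame representation of $\pi_1(\mathbf G_m)$. The inertia groups at $0$ and $\infty$ would then have the same image, whereas the prescribed images have orders $4\ell$ and $4$. So Theorem~\ref{types}(b) is false without its hypothesis.
\end{remark}

\subsection{Strategy of the proof of Theorem~\ref{general}}\label{strategy}

We compare a lower bound for the dimension of a deformation ring with an upper bound for the dimension of its special fibre. This way of producing lifts is due to de Jong \cite{dJ} and to Khare and Wintenberger \cite{KW}. As in Kisin's work \cite{Ki}, the global ring is presented over the local ones. The usual count of relations loses $h^0(\Gamma,\Fg^*(1))$ dimensions, and one normally assumes this number to be zero. We instead restrict the obstruction classes to $X_{\bar k}$ and show that they vanish there.

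We may assume $\Sigma\neq\emptyset$. Otherwise we add a new place to both $S$ and $\Sigma$, and prescribe an unramified lift at it.

Test rings $A$ are complete noetherian local $\CO$-algebras with residue field $\BF$. We put $\widehat G(A)=\ker(G(A)\to G(\BF))$. Let $R$ and $R_v$ be the universal rings for lifts of $\rhobar$ and $\rhobar|_{G_v}$, not taken up to conjugation. They are noetherian because $\ell\neq p$. Let $R_v^\tau$ be the quotient of $R_v$ by the intersection of the kernels of all points $R_v\to\Zl$ that have the type of $\rho_v$. This ring is flat over $\CO$. The following is proved in Section~\ref{localsec}.

\begin{prop}\label{local}
\begin{itemize}
\item[(a)] $\dim R_v^\tau\ge1+\dim G$.
\item[(b)] Let $r:G_v\to G(\Zl)$ be given by a point of $R_v^\tau$, and let $\mathrm{ad}\,r$ be its adjoint representation over $\Ql$. If $H^2(G_v,\mathrm{ad}\,r)=0$, then $r$ has the type of $\rho_v$.
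\end{itemize}
\end{prop}

Consider tuples $(\rho,(\alpha_v)_{v\in\Sigma})$, where $\rho$ is a lift of $\rhobar$ to $A$ and $\alpha_v\in\widehat G(A)$. The group $\widehat G(A)$ acts freely on them, by conjugation on $\rho$ and by left translation on the $\alpha_v$. Normalizing one $\alpha_v$ to be $1$, we see that the quotient functor is represented by a power series ring $R^\Sigma$ over $R$ in $(|\Sigma|-1)\dim G$ variables. The lifts $\alpha_v^{-1}\rho|_{G_v}\alpha_v$ make $R^\Sigma$ an algebra over $\widehat\bigotimes_{v\in\Sigma}R_v$. We set
$$R_\loc=\widehat{\bigotimes}_{v\in\Sigma}R_v^\tau,\qquad D=R^\Sigma\otimes_{\widehat\otimes R_v}R_\loc .$$

The lower bound comes from the following key lemma.

\begin{lemma}\label{key}
Under the hypotheses of Theorem~\ref{general} there is a presentation
$$D\cong R_\loc[[x_1,\dots,x_a]]/(f_1,\dots,f_a).$$
\end{lemma}

For the upper bound, let $R_1$ be the quotient of $R$ on which $\nu(\rho(\phi))$ equals the Teichm\"uller lift of $\nu(\rhobar(\phi))$. It is cut out by $c$ equations.

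\begin{lemma}\label{fibre}
$\dim R_1/\varpi\le\dim G-c$.
\end{lemma}

Both lemmas are proved in Section~\ref{keysec}, where the proof of the theorem is then completed.

\subsection{Local deformations of a given type}\label{localsec}

Statements like Proposition~\ref{local} are known for $p$-adic fields, see \cite{BG}. We give a direct argument.

\begin{proof}[Proof of Proposition~\ref{local}]
The set of points with the type of $\rho_v$ is stable under $\mathrm{Gal}(\Ql/E)$. So the formation of $R_v^\tau$ commutes with finite extension of $\CO$, and it suffices to consider a point $x:R_v\to\CO$. Let $r$ be the corresponding lift.

Choose a basis $e_1,\dots,e_{\dim G}$ of $\mathrm{Lie}(G_E)$ whose first $j$ members span the Lie algebra of the centralizer of $r(I_v)$. After multiplying the $e_i$ by a high power of $\ell$, the elements
$$z=\exp\Bigl(\sum_{i\le j}u_ie_i\Bigr),\qquad h=\exp\Bigl(\sum_{i>j}u_ie_i\Bigr)$$
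lie in $\widehat G(\CO[[u]])$, where $u=(u_1,\dots,u_{\dim G})$. Since $z$ centralizes $r(I_v)$, the formulas
$$\sigma\mapsto h\,r(\sigma)\,h^{-1}\quad(\sigma\in I_v),\qquad\Frob_v\mapsto h\,r(\Frob_v)\,z\,h^{-1}$$
define a representation of $G_v=I_v\rtimes\widehat\BZ$, and hence a map $f:R_v\to\CO[[u]]$.

Let $\widehat R_x$ be the completion of $R_v[1/\ell]$ at $x$. The induced map $\widehat R_x\to E[[u]]$ is injective on tangent spaces. Indeed, for a tangent vector in the kernel, restriction to $I_v$ shows that the $u_i$ with $i>j$ vanish, and evaluation at $\Frob_v$ then shows that the others do. So $\widehat R_x\to E[[u]]$ is surjective.

For (a), take $r=\rho_v$. All $\Zl$-points of $\CO[[u]]$ have the type of $\rho_v$, and their kernels intersect in zero. Thus $f$ factors through $R_v^\tau$. It follows that $\dim R_v^\tau[1/\ell]\ge\dim G$, which gives (a).

For (b), the tangent space of $\widehat R_x$ embeds in the space of cocycles $Z^1(G_v,\mathrm{ad}\,r)$. By the local Euler characteristic formula, this has dimension $\dim G$. Hence $\widehat R_x\cong E[[u]]$. Let $U\subset\mathrm{Spec}\,R_v[1/\ell]$ be the set of points at which the universal lift, restricted to $I_v$, is geometrically conjugate to $r|_{I_v}$. It is the image of a closed subscheme of $G\times\mathrm{Spec}\,R_v[1/\ell]$, so it is constructible. It contains the image of $\mathrm{Spec}\,\widehat R_x$, which consists of all generizations of $x$. Therefore $U$ is a neighbourhood of $x$. As $x$ lies in the closure of the set of points with the type of $\rho_v$, one of these points lies in $U$. This proves (b).
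\end{proof}

\subsection{Local lifts with the same conductor}

Here $G=\GL_n$. The construction is that of minimally ramified lifts in \cite[\S2.4.4]{CHT}. For tame representations it appears in \cite{BK1}.

\begin{prop}\label{minimal}
Every $\bar r:G_v\to\GL_n(\Fl)$ has a lift $r$ to $\Zl$ which has the same Artin conductor, and for which $\det r|_{I_v}$ has finite order prime to $\ell$.
\end{prop}

\begin{proof}
Let $P$ be the kernel of $I_v\to\BZ_\ell(1)$. Its order is prime to $\ell$. So an irreducible constituent $\overline\theta$ of $\bar r|_P$ has dimension prime to $\ell$ and has a unique lift $\theta$. Let $H\subset G_v$ be the stabilizer of $\theta$. Since $(H\cap I_v)/P$ is pro-$\ell$, the representation $\theta$ has a unique extension to $H\cap I_v$ whose determinant has finite order prime to $\ell$. By uniqueness this extension is $H$-invariant. It therefore extends to $H$, as $H/(H\cap I_v)\cong\widehat\BZ$. We denote this extension by $\theta$ as well, choosing it trivial if $\theta|_P$ is trivial.

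By Clifford theory, $\bar r$ is a direct sum of representations $\Ind_H^{G_v}(\overline\theta\otimes\bar u)$, where $\bar u$ is a representation of $H/P\cong\BZ_\ell\rtimes\widehat\BZ$. This group has generators $t,\varphi$ with $\varphi t\varphi^{-1}=t^b$, where $b$ is a power of $p$.

Put the unipotent matrix $\bar u(t)$ in Jordan form, and let $B$ be the same Jordan matrix over $\CO$. As $b$ is a unit, $B^b$ is conjugate to $B$ over $\CO$. The centralizer of a unipotent Jordan matrix has the same dimension over every field. So the solution spaces of $AB=B^bA$ over $E$ and over $\BF$ have equal dimension, and $\bar u(\varphi)$ lifts to a solution over $\CO$. This defines a lift $u$ of $\bar u$. Let $r$ be the sum of the $\Ind_H^{G_v}(\theta\otimes u)$.

The Swan conductors of $r$ and $\bar r$ agree because wild inertia lies in $P$. Invariants under $I_v$ occur only in the summand with $\theta=1$, where for both $r$ and $\bar r$ their dimension is the number of Jordan blocks of $B$. So the Artin conductors agree.

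Finally, $r|_{I_v}$ is a sum of representations induced from subgroups with cyclic quotient of $\ell$-power order, and the inducing representations have determinant of order prime to $\ell$. The sign characters in the formula for the determinant of an induced representation are trivial because $\ell$ is odd. The assertion on $\det r$ follows.
\end{proof}

\subsection{Proof of the two lemmas and of Theorem~\ref{general}}\label{keysec}

\begin{proof}[Proof of Lemma~\ref{key}]
For a discrete $\BF[\Gamma]$-module $M$, let $H^i_\Sigma(M)$ be the cohomology of the complex
$$\mathrm{Cone}\Bigl(C^\bullet(\Gamma,M)\to\bigoplus_{v\in\Sigma}C^\bullet(G_v,M)\Bigr)[-1].$$
Define $\Hbar^i_\Sigma(M)$ in the same way, using $\Gbar$ and the inertia groups at the geometric points above $\Sigma$. By Shapiro's lemma $\Hbar^i_\Sigma(M)=H^i_\Sigma(M\otimes\mathcal C)$, where $\mathcal C$ is the module of locally constant functions $G_k\to\BF$. The endomorphism $\phi-1$ of $\mathcal C$ is surjective with kernel $\BF$. This gives exact sequences
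\begin{equation}\label{HS}
0\to\Hbar^{i-1}_\Sigma(M)_{G_k}\to H^i_\Sigma(M)\to\Hbar^i_\Sigma(M)^{G_k}\to0 .
\end{equation}

Let $M$ be finite, put $Y=X\cup\Sigma$, and let $j:X\to Y$ be the inclusion. An affine curve is a $K(\pi,1)$, so $\Hbar^i_\Sigma(M)=H^i(Y_{\bar k},j_!M)$. These groups are finite, and $\Hbar^0_\Sigma(M)=0$ since $\Sigma\ne\emptyset$. If $\Sigma\neq S$, then $Y$ is affine and $\Hbar^2_\Sigma(M)=0$. If $\Sigma=S$, then $\Hbar^2_\Sigma(M)=M_{\Gbar}(-1)$ by Poincar\'e duality. The invariants and coinvariants of $G_k$ on $\Hbar^1_\Sigma(\Fg)$ have the same dimension, so (\ref{HS}) yields
\begin{equation}\label{balance}
a:=\dim H^1_\Sigma(\Fg)=\dim\ker\bigl(H^2_\Sigma(\Fg)\to\Hbar^2_\Sigma(\Fg)\bigr).
\end{equation}

The tangent space of $D$ relative to $R_\loc$ is $H^1_\Sigma(\Fg)$. Choose a surjection $P=R_\loc[[x_1,\dots,x_a]]\to D$, and let $J$ be its kernel. A non-zero functional $\lambda$ on $J/\Fm_PJ$ defines a quotient $P_\lambda$ of $P$ that is an extension of $D$ by $\BF$. Being an $R_\loc$-algebra, $P_\lambda$ carries local lifts $r_v$ for $v\in\Sigma$.

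Let $(\rho,(\alpha_v))$ represent the universal object over $D$. Lift $\rho$ to a continuous map $\rho':\Gamma\to G(P_\lambda)$, and lift each $\alpha_v$ to some $\alpha'_v$. The failure of $\rho'$ to be multiplicative is a $2$-cochain on $\Gamma$ with values in $\Fg$. The difference between $\rho'|_{G_v}$ and $\alpha'_vr_v\alpha_v'^{-1}$ is a $1$-cochain on $G_v$. Together these form a cocycle, whose class $o(\lambda)\in H^2_\Sigma(\Fg)$ is linear in $\lambda$. If $o(\lambda)=0$, then $\rho'$ can be corrected to a homomorphism with restrictions $\alpha'_vr_v\alpha_v'^{-1}$, and $P_\lambda\to D$ has a section over $R_\loc$. This is impossible, since $P_\lambda$ and $D$ have the same relative tangent space. Hence
$$o:\Hom(J/\Fm_PJ,\BF)\longrightarrow H^2_\Sigma(\Fg)$$
is injective. By (\ref{balance}) and Nakayama's lemma, it remains to prove the following.

\smallskip
\textbf{Claim:} The image $\bar o(\lambda)$ of $o(\lambda)$ in $\Hbar^2_\Sigma(\Fg)$ is zero.
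\smallskip

This is clear if $\Sigma\neq S$. Let $\Sigma=S$. The class $\bar o(\lambda)$ is $G_k$-invariant, so by (ii) it suffices to show that its image in $\Hbar^2_S(\Fc)$ vanishes. That image is the obstruction to lifting $\nu\circ\rho|_{\Gbar}$ to $P_\lambda$ in such a way that the lift agrees with the $\nu\circ r_v$ on the inertia groups above $S$.

By (i) and the definition of $R_v^\tau$, we have $\nu\circ r_v=\eta$ on $I_v$. Likewise $\nu\circ\rho=\eta$ on $I_v$. Thus $\delta=(\nu\circ\rho)\eta^{-1}$ is unramified everywhere, and it takes values in the abelian pro-$\ell$ group $\widehat{G^{\rm ab}}(D)$. Its restriction to $\Gbar$ therefore factors through the $\ell$-adic Tate module of the Jacobian of $\widetilde X$. This is a free $\BZ_\ell$-module, so $\delta|_{\Gbar}$ has an everywhere unramified lift $\delta'$ to $P_\lambda$. Then $\delta'\eta$ is the required lift, and the claim is proved.
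\end{proof}

The proof of Lemma~\ref{fibre} uses three known results.
\begin{itemize}
\item[(A)] A representation of $\Gamma$ over a local field of odd characteristic $\ell\neq p$ has finite image on $\Gbar$ (\cite{dJ}, \cite{Ga}).
\item[(B)] Over an algebraically closed field, a finite tuple in $G$ that generates an irreducible subgroup has a closed conjugacy class, and its centralizer is finite modulo the centre of $G$ (Richardson; see \cite[Prop.~2.13]{BMR}).
\item[(C)] For a finite group $\Delta$, the variety $\Hom(\Delta,G)/\!/G$ is finite in every characteristic (\cite[Thm.~1.2]{Ma}).
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{fibre}]
Let $\BF'/\BF$ be finite and let $\rho$ be the lift given by a local homomorphism $R_1/\varpi\to\BF'[[t]]$. We first show that $\rho$ is conjugate to $\rhobar$ over an algebraic closure $L$ of $\BF'((t))$.

Flag varieties are proper, so $\rho$ is irreducible over $L$. By (A), the group $\rho(\Gbar)$ is finite. Hence some power of $\rho(\phi)$ centralizes the image of $\rho$, and by (B) a further power is central in $G$. Now $\nu(\rho(\phi))$ has finite order, and $\nu$ has finite kernel on the centre. So $\rho(\phi)$ has finite order and $\rho$ factors through a finite group $\Delta$. By (C), the generic point and the closed point of $\mathrm{Spec}\,\BF'[[t]]$ have the same image in $\Hom(\Delta,G)/\!/G$. The conjugacy classes of $\rho$ and $\rhobar$ are closed by (B), so they coincide.

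Now let $A$ be a quotient of $R_1/\varpi$ that is a domain of positive dimension. The kernels of the local homomorphisms $A\to\BF'[[t]]$ intersect in zero. By what we have shown, the universal lift over $A$ factors through the finite group $\rhobar(\Gamma)$. Moreover the resulting $A$-point of $\Hom(\rhobar(\Gamma),G)$ lies on the conjugacy class $\Omega$ of $\rhobar$, taken with its reduced structure. The ring $A$ is topologically generated by the coordinates of this point. So it is a quotient of the completed local ring of $\Omega$ at $\rhobar$, and $\dim A\le\dim\Omega\le\dim G-c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Proposition~\ref{local}(a) and flatness, $R_\loc$ has dimension at least $1+|\Sigma|\dim G$. Put $D_1=D\otimes_RR_1$. Lemma~\ref{key} gives
$$\dim D_1\ge1+|\Sigma|\dim G-c .$$
On the other hand, $D_1$ is a quotient of a power series ring over $R_1$ in $(|\Sigma|-1)\dim G$ variables. So Lemma~\ref{fibre} gives
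$$\dim D_1/\varpi\le|\Sigma|\dim G-c .$$
Hence $\varpi$ is not nilpotent in $D_1$, and $D_1$ has a point with values in the ring of integers of a finite extension of $E$. Let $(\rho,(\alpha_v))$ correspond to it. By class field theory $\nu\circ\rho$ has finite image on $\Gbar$. Since $\nu(\rho(\phi))$ has finite order, so does $\nu\circ\rho$.

It remains to identify the types. As $\rho$ is irreducible, the Zariski closure of its image in the adjoint group is reductive with finite centre. All characters of this closure therefore have finite order. So $\mathrm{ad}\,\rho$ is a sum of irreducible representations with determinants of finite order, and it is pure of weight $0$ by \cite[Thm.~VII.6]{Laf}. By \cite[Lemme 1.8.1]{De}, the weights of $(\mathrm{ad}\,\rho)^{I_v}$ are at most $0$. Hence $H^0(G_v,\mathrm{ad}\,\rho(1))=0$, and $H^2(G_v,\mathrm{ad}\,\rho)=0$ by local duality. For $v\in\Sigma$, Proposition~\ref{local}(b) now shows that $\alpha_v^{-1}\rho|_{G_v}\alpha_v$ has the type of $\rho_v$.
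\end{proof}

\section{Proof of the counting theorem}

We bound the number of congruences between cusp forms by a discriminant, an idea used for classical modular forms by Centeleghe \cite{Ce}. The discriminant is estimated by means of Rankin--Selberg $L$-functions.

Put $Q=q^m$ and $X_m=\widetilde X\otimes\BF_Q$. Degrees are taken over $\BF_Q$, and implied constants depend only on $\widetilde X$ and $n$. An irreducible geometric representation mod $\ell$ that is fixed by Frobenius extends to $\pi_1(X_m)$, and this extension has an unramified lift by Theorem~\ref{level}. This proves $T_{n,\ell}(m)\le T_n(m)$, for all $n\ge1$.

Fix a divisor $\mathfrak d$ of degree one on $X_m$. Let $\CA$ be the set of geometrically irreducible $n$-dimensional $\Ql$-representations of $\pi_1(X_m)$ whose determinant is trivial on $\mathfrak d$. Each Frobenius-fixed geometric representation has exactly $n$ such extensions, which differ by the characters $\zeta^{\deg}$ with $\zeta^n=1$. So $A:=|\CA|=nT_n(m)$.

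We identify the members of $\CA$ with their systems of Frobenius polynomials. By \cite[Thm.~VII.6]{Laf}, these have coefficients in $\overline\BQ$, and the set $\CA$ is independent of $\ell$ and stable under $\mathrm{Gal}(\overline\BQ/\BQ)$. By the same theorem, an eigenvalue $\alpha$ of $\Frob_x$ has all its complex absolute values equal to $1$, and $Q^{n\deg x}\alpha$ is an algebraic integer. Let $A_\ell$ be the number of distinct semisimplified reductions mod $\ell$ of members of $\CA$.

\begin{lemma}\label{disc}
$\sum_{\ell\nmid 2p}(A-A_\ell)\log\ell=O(mQ^d)$.
\end{lemma}

\begin{proof}
We may assume $A>0$. Let $\mu=(\mu_x)$ run over the families of partitions with at most $n$ parts, indexed by the closed points of $X_m$ and almost all empty. Put $|\mu|=\sum_x|\mu_x|\deg x$. Let $s_\mu(\rho)$ be the product of the Schur polynomials $s_{\mu_x}$, evaluated at the eigenvalues of $\rho(\Frob_x)$. Cauchy's identity gives
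$$L(\rho\otimes\rho'^\vee,t)=\sum_\mu s_\mu(\rho)\,s_\mu(\rho'^\vee)\,t^{|\mu|}.$$
Let $N=n^2(2g-2)$. If $\rho,\rho'\in\CA$ are not geometrically isomorphic, this series is a polynomial of degree $N$. If $\rho=\rho'\otimes\zeta^{\deg}$, it equals
$$\frac{P(\zeta t)}{(1-\zeta t)(1-Q\zeta t)},$$
where $P$ depends only on $\rho'$, has degree $N+2$, and has its zeros on the circle $|t|=Q^{-1/2}$ by \cite{De}. For $j>N$ the coefficient of $t^j$ is then $\zeta^j(c_1+c_2Q^j)$, with non-zero constants $c_1,c_2$ depending only on $\rho'$.

Put $M=N+2n$. We claim that the functions $s_\mu$ with $|\mu|\le M$ span all functions on $\CA$. Suppose that $\sum_\rho b_\rho s_\mu(\rho)=0$ for all these $\mu$. Multiplying by $s_\mu(\rho'^\vee)$ and summing over $|\mu|=j$ gives
$$(c_1+c_2Q^j)\sum_{\zeta^n=1}b_{\rho'\otimes\zeta^{\deg}}\,\zeta^j=0\qquad(N<j\le M).$$
The first factor vanishes for at most one $j$. So the second vanishes for every residue class of $j$ modulo $n$, and $b_{\rho'}=0$. This proves the claim.

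Choose $\mu_1,\dots,\mu_A$ with $|\mu_i|\le M$ such that the square matrix
$$B=\bigl(Q^{n|\mu_i|}s_{\mu_i}(\rho)\bigr)_{i,\rho}$$
is invertible. Its entries are algebraic integers of absolute value at most $(nQ^n)^M$, and $\mathrm{Gal}(\overline\BQ/\BQ)$ permutes its columns. So $BB^t$ is an integer matrix, and by Hadamard's inequality
$$0<|\det BB^t|\le\bigl(A\,(nQ^n)^{2M}\bigr)^A .$$
Modulo the chosen prime above $\ell$, the matrix $B$ has at most $A_\ell$ distinct columns. Hence $BB^t$ has rank at most $A_\ell$ modulo $\ell$, and $\ell^{A-A_\ell}$ divides its determinant. Since $A=O(Q^d)$ by (\ref{yu}), the lemma follows.
\end{proof}

\begin{lemma}\label{reducible}
$A_\ell\le nT_{n,\ell}(m)+O(Q^{d-1})$, uniformly for $\ell\nmid2p$.
\end{lemma}

\begin{proof}
At most $nT_{n,\ell}(m)$ of the reductions are geometrically irreducible. Write any other reduction as $\bigoplus_i\sigma_i$ with $\sigma_i$ irreducible. By (\ref{clifford}), $\sigma_i$ is induced from a geometrically irreducible representation of some dimension $n_i$ over a constant extension of some degree $s_i$. Here $\sum s_in_i=n$ and $\sum s_i\ge2$.

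Up to twists by characters $\alpha^{\deg}$, there are at most $T_{n_i,\ell}(ms_i)\le T_{n_i}(ms_i)$ choices for $\sigma_i$. By (\ref{yu}), which also holds in rank one, the total number of choices is $O(Q^e)$ with
$$e=\sum_is_i\bigl(n_i^2(g-1)+1\bigr).$$
Merging two geometric constituents of dimensions $a$ and $b$ raises this exponent by $2ab(g-1)-1\ge1$. So $e\le d-1$.

It remains to see that only $O(1)$ systems of twists can occur. Join $i$ and $j$ if $\sigma_i\cong\sigma_j$, or if there is a non-split extension between them in either order. The resulting graph is connected. Otherwise a lattice in the $\ell$-adic representation would split canonically modulo each power of $\varpi$, contradicting irreducibility. If $\sigma$ and $\sigma'\otimes\alpha^{\deg}$ are joined, then $\alpha^{\pm1}$ is an eigenvalue of Frobenius on the geometric $H^0$ or $H^1$ of $\sigma^\vee\otimes\sigma'$ or of its dual. These spaces have dimension $O(1)$. So the twists are determined up to $O(1)$ choices and one common twist, and the condition at $\mathfrak d$ leaves at most $n$ values for the latter.
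\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
By Lemma~\ref{reducible}, for $C$ large enough we have
$$n\bigl(T_n(m)-T_{n,\ell}(m)-CQ^{d-1}\bigr)\le A-A_\ell .$$
The right side is non-negative, so Lemma~\ref{disc} gives the stated inequality after enlarging $C$. By (\ref{yu}), for large $m$ each prime with $T_{n,\ell}(m)<(1-\varepsilon)Q^d$ contributes at least $\frac\varepsilon2Q^d\log\ell$ to its left side. This proves the last assertion.
\end{proof}

\end{document}
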